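\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\DD}{\mathcal D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bD}{\overline\Delta}

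\begin{document}

\title{Julia sets with several geometric measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graczyk and Smirnov asked whether the geometric measure of a rational map must be unique, and whether it must be non-atomic. We show that both answers are negative, already for cubic polynomials and for Julia sets of dimension less than two. For every $\de\in(0,2)$ and every $k$ we construct a polynomial Julia set of Hausdorff and hyperbolic dimension $\de$ whose $\de$-conformal probability measures form a simplex with $k$ vertices. Any number of vertices less than $k$ can be made purely atomic, and the others non-atomic. The Poincar\'e series of these polynomials converge at the critical exponent, and both the Hausdorff and the packing measure of the Julia set vanish. The proof rests on a recursive estimate for truncated Poincar\'e series, after Avila and Lyubich.
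\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

A fractal generated by a conformal dynamical system is expected to come with a preferred measure. For a hyperbolic Julia set this is the Hausdorff measure. For the limit set of a geometrically finite Kleinian group it is the Patterson--Sullivan measure. In both cases the measure is determined by its transformation rule and has no atoms. We will see that for polynomials both properties can fail, in every dimension between zero and two.

Let $f$ be a rational map with Julia set $J=J(f)$. We will deal with the following objects.

\smallskip\noindent$\bullet$
A measure $\mu$ on $J$ is {\it $\de$-conformal} if
\[
\mu(fE)=\int_E|Df|^\de\,d\mu
\]
for all Borel sets $E$ on which $f$ is injective.

\smallskip\noindent$\bullet$
The least exponent of a conformal measure is denoted by $\de_*$. It is equal to the {\it hyperbolic dimension} $\HD_\hyp(J)$, the supremum of the Hausdorff dimensions of hyperbolic subsets \cite{DU,Prz}.

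\smallskip\noindent$\bullet$
When $\de_*=\HD(J)$, a $\de_*$-conformal probability measure is called {\it geometric}.

\smallskip\noindent$\bullet$
The {\it Poincar\'e series} is
\begin{equation}\label{series}
\Xi_\de(f,z)=\sum_{n\ge0}\ \sum_{f^ny=z}|Df^n(y)|^{-\de}.
\end{equation}

Graczyk and Smirnov \cite[\S1.2]{GS} proved that the geometric measure is unique and non-atomic under a summability condition on the critical orbits. They recorded as open whether these two properties hold in general. Neither does.

\begin{thmA}[Atoms and Non-uniqueness]
For every $\de\in(1,2)$ there is a cubic polynomial whose Julia set is connected, has Hausdorff dimension $\de$, and carries both a purely atomic and a non-atomic geometric measure. There is another one whose Julia set, also connected and of dimension $\de$, carries two mutually singular non-atomic geometric measures.
\end{thmA}

In our examples all geometric measures can be listed, and the dimension can be arbitrarily small.

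\begin{thmB}[Simplex of Geometric Measures]
Let $\de\in(0,2)$ and let $0\le k_0<k$ be integers. There is a polynomial $f$ of degree $2k+1$ with
\[
\de_*=\HD_\hyp(J)=\HD(J)=\de
\]
whose geometric measures are exactly the convex combinations of $k$ mutually singular measures $\mu_1,\dots,\mu_k$. The first $k_0$ of them are purely atomic and the others are non-atomic. Each of them gives full mass to a set of Hausdorff dimension zero.

If $\de>1$, then $f$ can be taken of degree $k+1$, with connected Julia set.
\end{thmB}

Theorem A is the case $k=2$. The reason behind these phenomena is the behavior of the series (\ref{series}) at the critical exponent.

\begin{thmC}[Convergent Type]
The polynomial in Theorem B can be chosen so that $\Xi_\de(f,z)<\infty$ at some point $z$ of the basin of infinity. Its Julia set has Minkowski dimension $\de$, and both its $\de$-dimensional Hausdorff measure and its $\de$-dimensional packing measure are zero.
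\end{thmC}

For $\de=2$ the series always converges in the basin of infinity, off the critical orbits, because the plane has locally finite area. The point of Theorem C is that $\de<2$. To our knowledge, no rational map of convergent type with $\HD(J)<2$ appears in the literature.

Finally, such maps are plentiful.

\begin{thmD}[Density]
Let $f_0$ be a polynomial of degree $k+1$ whose critical points are simple and land on repelling cycles, none of them lying in the forward orbit of another. Let $\HD(J(f_0))<\de<2$ and $0\le k_0<k$. Then $f_0$ is a limit of polynomials of degree $k+1$ with connected Julia sets and with all the properties listed in Theorems B and C.

In particular, quadratic polynomials of convergent type with $\HD(J)<2$ are dense in the boundary of the Mandelbrot set.
\end{thmD}

\subsection{Methods}

Avila and Lyubich \cite{AL} bound a Poincar\'e series by truncating it, sorting the backward orbits according to their visits to a renormalization domain, and thereby estimating the truncated series in terms of itself. We apply this idea along a sequence of perturbations, keeping the exponent $\de$ fixed.

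Start with a polynomial $f$ whose non-escaping critical points $c_1,\dots,c_k$ are preperiodic, and whose Julia set has dimension less than $\de$. Each $c_l$ gives rise to an atomic $\de$-conformal measure. These measures are not geometric, since $\de$ is too large.

We now perturb $f$ so that a return map near $c_1$ becomes close to a prescribed quadratic polynomial $g$, whose Julia set is a Cantor set of dimension just below $\de$. The dimension of the big Julia set jumps almost to $\de$. However, the little Cantor set is visited so rarely that the Poincar\'e series based at $c_2,\dots,c_k$ hardly change. This is expressed by a {\it Recursive Estimate}
\begin{equation}\label{intro-rec}
M\le\Xi_\de(f,z)+o(1)+K\eps M,
\end{equation}
where $M$ is a truncated Poincar\'e series of the perturbed map and $\eps$ is arbitrarily small. In \cite{AL} the coefficients of the recursion are computed with the area or with a conformal measure. Here we use the atomic measure defined by the truncated series itself.

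The perturbation is arranged so that $c_1$ leaves the renormalization domain and lands on a repelling cycle again. So the step can be repeated. In the limit the dimension reaches $\de$, and the $k$ measures become geometric. An atom survives at a critical point that is never perturbed, while at the other critical points the atoms are split up at each visit.

\subsection{Some history}

Conformal measures on Julia sets were introduced by Sullivan \cite{S1}, who settled the hyperbolic case. Uniqueness and absence of atoms were later proved for parabolic maps \cite{ADU}, for maps without recurrent critical points \cite{U}, for geometrically finite maps \cite{McM1}, and under summability conditions \cite{GS}. See also \cite{LS} for backward contracting maps. For any rational map, at most one conformal probability measure lives on the conical set \cite{DMNU,McM1}. Prado \cite{Pra} proved ergodicity, and hence uniqueness, for large classes of unicritical polynomials. Atomic conformal measures with {\it non-minimal} exponents are classical, see \cite{McM1,GS}.

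The closest earlier result is \cite[Theorem E]{AL}. It provides quadratic-like maps, for instance suitable renormalization fixed points, of convergent type with $\de_*<2$. That theorem does not provide rational maps, and in its examples the geometric measure is still unique and non-atomic. The positive area Julia sets of \cite{AL2} have $\de_*<\HD(J)$, so they carry no geometric measure at all.

For finitely generated Kleinian groups nothing like Theorem A can happen. If the limit set has dimension less than two, then the group is geometrically finite \cite{BJ}, and the conformal density of that dimension is unique and non-atomic \cite{S2}.

Several ingredients below are borrowed. The rescaling near a preperiodic critical point comes from \cite{DH,EE,McM2}. Little Cantor Julia sets were used to raise the dimension by Kawahira and Kisaka \cite{KK}. The supply of Cantor Julia sets of dimension close to two is due to Shishikura \cite{Sh}. Controlling a limit of conformal measures through their mass near the critical points is the method of \cite{McM1,RL}. The passage from the Poincar\'e series to the Minkowski dimension is Bishop's \cite{B}.

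\subsection{Organization of the paper}

\S\ref{background} collects the standard facts that we need. In \S\ref{admissible} we describe the maps that occur at finite stages of the construction, together with their conformal measures. The perturbation is built in \S\ref{renorm}. The Recursive Estimate is proved in \S\ref{recursive}. In \S\ref{limit} we pass to the limit and prove Theorems A--D. We close in \S\ref{remarks} with remarks and questions.

\section{Background}\label{background}

\subsection{Notations and terminology}

We write $\D_r(z)$ for the open disk of radius $r$ about $z$, and $\D_r=\D_r(0)$. The total mass of a measure $\nu$ is $|\nu|$. The filled Julia set of a polynomial is $K(f)$. We let $g_a(z)=z^2+a$, and we denote the Mandelbrot set by $\mathcal M$. The signs $\lesssim$ and $\asymp$ stand for inequalities up to multiplicative constants.

{\it The exponent $\de\in(0,2)$ is fixed once and for all}, and $\Xi=\Xi_\de$.

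A {\it marked family} is a holomorphic family $f_\tau$ of polynomials of a fixed degree, parametrized by an open set $\TT\subset\C^k$. It comes with $k$ distinct simple critical points $c_1,\dots,c_k$, depending holomorphically on $\tau$, and with a round disk $\Delta$. We require that for all $\tau$,
\[
f_\tau^{-1}(\bD)\subset\Delta,
\]
and that the images of all unmarked critical points lie outside $\bD$. Then all points outside $\Delta$ escape. We fix a base point $z_0\in\partial\Delta$.

\subsection{Standard facts}

We will use the following.

\smallskip\noindent(F1)
The set $K(f)$ and its area depend upper semicontinuously on $f$. The hyperbolic dimension is lower semicontinuous, because hyperbolic sets persist under perturbation and their dimension varies continuously \cite[\S1]{Sh}.

\smallskip\noindent(F2)
A measure is $\de$-conformal if and only if
\[
\int\phi\,|Df|^\de\,d\mu=\int\sum_{fy=z}\phi(y)\,d\mu(z)
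\]
for all continuous $\phi$, the preimages being counted with multiplicity. Hence if $f_j\to f$, then weak limits of $\de$-conformal measures on $J(f_j)$ satisfy the same rule for $f$. They are supported on $K(f)$.

\smallskip\noindent(F3)
For $a\notin\mathcal M$ the map $g_a$ is hyperbolic. The function $\HD(J(g_a))$ is continuous on the connected set $\C\sm\mathcal M$ \cite{Ru}. It tends to $0$ at infinity, and its supremum is $2$ \cite[\S1]{Sh}. By Bowen's formula, if $\HD(J(g_a))<\de$, then the terms of order $n$ of $\Xi(g_a,z)$ have an exponentially small sum, uniformly for $z$ near $J(g_a)$. If $\HD(J(g_a))=\de$, then the series diverges.

\smallskip\noindent(F4)
Suppose that every critical point of a polynomial $f$ either escapes or lands on a repelling cycle. Then $K(f)=J(f)$ has zero area and $\HD(J(f))<2$. If $\HD(J(f))<\de$, then $\Xi(f,z)$ converges off the critical orbits \cite{McM1,GS}. Moreover, $f$ expands an orbifold metric near $J(f)$ \cite[Ch.~V]{CG}. So for every $\rho>0$ there is $r>0$ such that all iterated pullbacks of all disks $\D_r(z)$, $z\in\bD$, have diameter less than $\rho$.

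\subsection{Subconformal measures}

Let $f$ belong to a marked family. A finite measure $\nu$ on $\bD$ is {\it subconformal} if
\[
\nu(fE)\ge\int_E|Df|^\de\,d\nu
\]
whenever $E\subset f^{-1}(\bD)$ and $f|E$ is injective. Splitting into sets of injectivity and iterating, we get
\begin{equation}\label{pull}
\nu(E)\le\int\sum_{y\in E,\ f^ny=z}|Df^n(y)|^{-\de}\,d\nu(z)
\end{equation}
for every Borel set $E\subset f^{-n}(\bD)$ free of critical points of $f^n$. In particular,
\begin{equation}\label{crude}
\nu(E)\le m\,A^{-\de}\,\nu(f^nE)\quad\text{if $f^n|E$ is at most $m$-to-one and $|Df^n|\ge A$ on $E$.}
\end{equation}

Suppose that $z$ is not a forward image of a critical point. Let $\nu_z$ be the measure that puts the mass $|Df^n(y)|^{-\de}$ at each $y\in f^{-n}(z)$, $n\ge0$. Thus $|\nu_z|=\Xi(f,z)$. Let $\nu_z^{[m]}$ be its truncation to $n\le m$. If $z=z_0$ or $z=c_l$, then $\nu_z^{[m]}$ is subconformal. Indeed, only the atom at $z$ needs checking, and $z_0\notin f^{-1}(\bD)$ while $Df(c_l)=0$.

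\subsection{Poincar\'e series away from the critical points}

Let $g$ be holomorphic near a compact set $X$ that contains no critical points. Put
\[
S_n(g,X,z)=\sum|Dg^n(y)|^{-\de},
\]
the sum being taken over all $y$ with $g^ny=z$ and $y,gy,\dots,g^{n-1}y\in X$. We let $S_0=1$. The next lemma is a version of the continuity lemma in \cite[\S2]{AL}.

\begin{lem}\label{stability}
Assume that $\sup_zS_n(g,X,z)\to0$, and that $g_j\to g$ uniformly near $X$. Then there are $C>0$ and $\theta<1$ such that $S_n(g_j,X,\cdot)\le C\theta^n$ for all $n$ and all large $j$. If $z_j\to z$, then
\[
\limsup_j\sum_nS_n(g_j,X,z_j)\le\sum_nS_n(g,X,z).
\]
\end{lem}

\begin{proof}
Fix $n$. Orbits of $g_j$ in $X$ accumulate on orbits of $g$ in $X$. Distinct preimages of $z_j$ cannot merge in the limit, since $X$ contains no critical points. So $S_n$ is upper semicontinuous in the pair $(g,z)$. Choose $n$ with $\sup_zS_n(g,X,z)<1/2$. By compactness the same inequality holds for $g_j$ when $j$ is large. As $\sup_zS_n$ is submultiplicative in $n$, the first assertion follows. The second one follows by dominated convergence.
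\end{proof}

For $a\notin\mathcal M$, let $w(g_a)\ge1$ be the largest term of the series $\Xi(g_a,0)$.

\begin{lem}\label{choice}
For every $\eps>0$ there is $a\notin\mathcal M$ such that
\[
\de-\eps<\HD(J(g_a))<\de\qquad\text{and}\qquad w(g_a)<\eps\,\Xi(g_a,0).
\]
\end{lem}

\begin{proof}
By (F3), there is a path in $\C\sm\mathcal M$ along which the dimension is less than $\de$, except at the endpoint $a_*$, where it equals $\de$. Let $a\to a_*$ along this path. Then $w(g_a)$ stays bounded, by uniform expansion near the Julia sets. On the other hand, $\Xi(g_a,0)\to\infty$, since each term is continuous in $a$ and $\Xi(g_{a_*},0)=\infty$.
\end{proof}

\section{Admissible maps}\label{admissible}

\subsection{Definition and examples}

Let $f=f_{\tau_0}$ belong to a marked family, and let $P(f)=\{f^n(c_l):\ n\ge1,\ 1\le l\le k\}$. We call $f$ {\it admissible} if the following conditions hold.

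\begin{itemize}
\item[(A1)] For each $l$, some iterate $f^{m_l}(c_l)$ is a repelling periodic point $p_l$. The finite set $P(f)$ contains no critical points.
\item[(A2)] The parameter $\tau_0$ is an isolated solution of the $k$ equations $f_\tau^{m_l}(c_l(\tau))=p_l(\tau)$, where $p_l(\tau)$ is the continuation of $p_l$.
\item[(A3)] $\Xi(f,z_0)<\infty$.
\end{itemize}

The set $\bD\sm P(f)$ is connected and is not visited by any critical orbit at positive times. So by the Koebe Distortion Theorem, (A3) implies that $\Xi(f,\cdot)$ converges locally uniformly on it.

\begin{lem}\label{examples}
\emph{(i)} A monic centered polynomial $f_0$ as in Theorem D is admissible in the family of all nearby monic centered polynomials.

\emph{(ii)} Let $A$ be large. Then $f(z)=Az\prod_{l=1}^k(z-l)^2$ is admissible in the family $f(z)+zq(z)$, where $q$ is a small polynomial of degree less than $k$.
\end{lem}

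\begin{proof}
(i) Mark all the critical points and take a large disk $\Delta$. Condition (A1) is assumed, and (A3) follows from (F4). The equations in (A2) imply algebraic equations of the form $f^{m+s}(c_l)=f^m(c_l)$. Their solutions have connected Julia sets. So they form a bounded algebraic set, which must be finite.

(ii) Let $\Delta=\D_{k+1}$, and mark the critical points $c_l=l$. The other critical points do not depend on $A$ and are not zeros of $f$. So their images lie outside $\bD$ when $A$ is large. Also, $f^{-1}(\bD)$ lies in a small neighborhood of $\{0,1,\dots,k\}$. All the $c_l$ are mapped to the repelling fixed point $0$, which gives (A1). The differential at $q=0$ of the map sending $q$ to the marked critical values is $q\mapsto(l\,q(l))_{l=1}^k$. It is invertible, which gives (A2).

Let $h(z)=|z|^{-\de/2}$ and $z\in\bD\sm\{0\}$. The preimage $y$ of $z$ near $0$ has $|y|\asymp|z|/A$ and $|Df(y)|\asymp A$. The other preimages have $|y|\asymp1$ and $|Df(y)|\asymp|Az|^{1/2}$. Hence
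\[
\sum_{fy=z}h(y)\,|Df(y)|^{-\de}\lesssim A^{-\de/2}h(z),
\]
with a constant independent of $A$. For large $A$ the left side is at most $h(z)/2$. Since $h$ is bounded below on $\bD$, iterating this inequality gives (A3).
\end{proof}

\subsection{Orbits avoiding the critical points}

Let $f$ be admissible. Put
\[
W_\rho=\bigcup_{l=1}^k\D_\rho(c_l(\tau_0)).
\]
For $\tilde f$ close to $f$ and $z\in\bD$, let $\Xi^\rho(\tilde f,z)$ be the part of the Poincar\'e series that comes from the preimages $y\in\tilde f^{-n}(z)$ with $y,\dots,\tilde f^{n-1}y\notin W_\rho$. It includes the term with $n=0$.

Fix $\rho_0$ so small that $\overline W_{\rho_0}\subset\Delta\sm P(f)$ and the $k$ disks are disjoint. Let
\[
K=1+\sup_{\overline W_{\rho_0}}\Xi(f,\cdot).
\]
This constant depends only on $f$.

\begin{lem}\label{restricted}
Let $\rho\le\rho_0$, and let $f_j\to f$ in the family.
\begin{enumerate}
\item The sum of the terms of order $n$ in $\Xi^\rho(f,\cdot)$ tends to $0$ uniformly on $\bD$.
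\item If $z_j\to z$ in $\bD\sm P(f)$, then $\limsup_j\Xi^\rho(f_j,z_j)\le\Xi(f,z)$.
\item For large $j$ we have $\Xi^\rho(f_j,\cdot)\le K$ on $W_\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
By (F4), there is $r>0$ such that every inverse branch contributing to $\Xi^\rho(f,z)$, $z\in\bD$, extends univalently to $\D_{2r}(z)$. Take a finite $r$-dense subset of $\bD$ disjoint from $P(f)$. By the Koebe Theorem, the sum in (1) is bounded by a constant times the sum of the terms of order $n$ of $\Xi(f,\cdot)$ at the points of this subset. This proves (1).

Let $Y\subset\Delta$ be a compact neighborhood of $f^{-1}(\bD)$ without unmarked critical points. By (1), Lemma \ref{stability} applies to $X=Y\sm W_\rho$. It gives (2). Assertion (3) follows from (2) by compactness.
\end{proof}

\subsection{Conformal measures}

For an admissible map, put
\[
\mu_l(f)=\nu_{c_l}/\Xi(f,c_l),\qquad l=1,\dots,k.
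\]
These are $\de$-conformal probability measures on $J(f)$, because $Df(c_l)=0$ and $f(c_l)$ carries no mass. By (A1), their sets of atoms are pairwise disjoint.

\begin{lem}\label{simplex}
Every $\de$-conformal measure $\mu$ on $J(f)$ is equal to $\sum_l\mu(\{c_l\})\,\nu_{c_l}$.
\end{lem}

\begin{proof}
The two measures agree on the preimages of the $c_l$. So their difference $\mu'$ is a non-negative conformal measure without atoms at the critical points. By (\ref{pull}) and Lemma \ref{restricted}(1), the points that never enter $W_\rho$ form a $\mu'$-null set. Applying (\ref{pull}) at the moment of first entry, we get $|\mu'|\le K\mu'(W_\rho)$. Now let $\rho\to0$.
\end{proof}

\subsection{Mass near a critical point}

The {\it linearizer} at a repelling point $p$ of period $s$ and multiplier $\la$ is the entire function $L$ with $L(0)=p$, $L'(0)=1$ and $f^s(L(u))=L(\la u)$.

\begin{lem}\label{annuli}
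Let $f$ belong to a marked family, and let $L$ be a linearizer that maps $\D_{2r_0}$ univalently into $\Delta$. Suppose that on a disk $\D_{2\varrho}(c)$ some iterate of $f$ has the form
\[
z\mapsto L(x+\phi(z)^2),
\]
where $\phi$ is univalent, $\phi(c)=0$ and $|x|+|\phi|^2\le r_0$. Then for every $\theta>0$ and every subconformal $\nu$,
\[
\nu\{z\in\D_\varrho(c)\sm\{c\}:\ |\phi(z)|^2\ge\theta|x|\}\le C\varrho^\de|\nu|.
\]
Here $C$ depends only on $\de$, $\theta$, $r_0$ and an upper bound for $|\la|$.
\end{lem}

\begin{proof}
Consider an annulus $\{r/2<|z-c|\le r\}$, $r=2^{-i}\varrho$, that meets the set in question. Let $b$ be the maximum of $|\phi|^2$ on it. Then $|x|\le b/\theta$. By the Koebe Theorem, $|\phi|^2\asymp b$ and $|\phi\phi'|\asymp b/r$ on the annulus.

Take the largest $n\ge0$ with $|\la|^n(|x|+b)\le r_0$. Then $|\la|^nb\asymp1$. The iterate $L(\la^n(x+\phi^2))$ of $f$ is at most two-to-one on the annulus, and its derivative is $\gtrsim1/r$. By (\ref{crude}), the annulus has mass $\lesssim r^\de|\nu|$. It remains to sum over $i$.
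\end{proof}

\section{Renormalization with an escaping critical point}\label{renorm}

{\it Throughout this section and the next, we fix an admissible map $f$ and a polynomial $g=g_{a_0}$ with $a_0\notin\mathcal M$ and $\HD(J(g))<\de$.} We will perturb the orbit of $c_1$. Of course, any other marked point would do as well.

\subsection{The return map}

By (A2), the $k-1$ equations with $l\ge2$ define an analytic curve through $\tau_0$. Take one of its local branches, and parametrize it injectively by $t$ near $0$. Near a point with small $t\ne0$, the curve coincides with this branch. We write $f_t$ for the corresponding maps, so that $f_0=f$.

Let $L_t$ be the linearizer at $p_1(t)$, with period $s$ and multiplier $\la_t$. By (A1), the critical point $c_1$ of $f^{m_1}$ is simple. So near $c_1$,
\begin{equation}\label{fold}
f_t^{m_1}(z)=L_t\big(x(t)+\phi_t(z)^2\big),
\end{equation}
where $\phi_t$ is univalent and $\phi_t(c_1(t))=0$. Here $x(0)=0$, and $x\not\equiv0$ by (A2). Changing the parameter, we assume that $x(t)=t^\kappa$ with $\kappa\ge1$.

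The preimages of $c_1$ accumulate at $p_1$. So $L_0(u_0)=c_1$ for some $u_0\ne0$. Moreover $L_0'(u_0)\ne0$, since $c_1$ is not a forward image of a critical point. Let $u_t$ be the continuation of $u_0$ with $L_t(u_t)=c_1(t)$. Write
\[
\phi_t(L_t(u_t+y))=h_t(b_ty),\qquad b_t\ne0,\quad h_t(y)=y+O(y^2).
\]
For large $N$, let $\La=b_t\la_t^N$. In the coordinate $\zeta=\La\phi_t(z)$, the iterate $f_t^{m_1+Ns}$ becomes
\begin{equation}\label{G}
G(\zeta)=\La\,h_t\Big(\frac{\zeta^2+a}{\La}\Big),\qquad\text{where }\ a=\La b_t\big(\la_t^Nt^\kappa-u_t\big).
\end{equation}

We use $a$ as a parameter, ranging over a small closed disk about $a_0$. The relation between $a$ and $t$ reads
\[
t^\kappa=\la_t^{-N}u_t+a\,b_t^{-2}\la_t^{-2N}.
\]
For $|t|\le N^{-2}$ the right side is $\la_0^{-N}u_0(1+O(1/N))$. Take a $\kappa$-th root and apply Rouch\'e's Theorem. We obtain a holomorphic injective solution $t=t_N(a)\ne0$, which is exponentially small in $N$. Along it,
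\[
\La=b_0\la_0^N(1+o(1)),\qquad|x(t)|\asymp|\La|^{-1},
\]
and $G\to g_a$ locally uniformly as $N\to\infty$.

Fix a large $R$ and a small $\eta>0$, and put
\[
\DD=\{|\zeta|\le\eta|\La|^{1/2}\},\qquad\AAA=\{R\le|\zeta|\le\eta|\La|^{1/2}\}.
\]
We identify subsets of $\DD$ with the corresponding subsets of the $z$-plane. By (\ref{G}), the map $G$ is at most two-to-one on $\DD$, and $0$ is its only critical point there. On $\AAA$ we have
\begin{equation}\label{square}
G(\zeta)=\zeta^2e^{\gamma(\zeta)},\qquad|\gamma(\zeta)|\le\tfrac1{10},\quad|\zeta\gamma'(\zeta)|\le\tfrac1{10}.
\end{equation}
In particular, $|G'(\zeta)|\ge|\zeta|$ on $\AAA$. Since $\phi_t$ has bounded distortion, the derivative of an iterate of $G$ is comparable with the derivative of the corresponding iterate of $f_t$. The constant does not depend on $N$ or on the iterate.

\subsection{Landing of the critical point}

Let $\hat G(\sigma)=2\sigma+\gamma(e^\sigma)$ be the lift of $G|\AAA$ to the logarithmic coordinate. It is univalent on its strip of definition, where $|\hat G'|\le3$. Its image contains the strip
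\[
2\log R+1<\Re\sigma<2\log(\eta|\La|^{1/2})-1.
\]
Let
\[
\beta_a(\sigma)=\sigma+\sum_{n\ge0}2^{-n-1}\log\Big(1+\frac a{g_a^n(e^\sigma)^2}\Big)
\]
be the logarithm of the B\"ottcher coordinate of $g_a$. It is univalent for $\Re\sigma>\log R+1$. Fix $n_0$ so large that $\omega=\beta_{a_0}(\log g^{n_0}(0))$ satisfies $\Re\omega>2\log R+3$.

Finally, fix a repelling periodic point $q$ of $f$ with $0<|\phi_0(q)|<\eta^2/10$. Let $q_t$ be its continuation.

\begin{lem}\label{landing}
There are integers $N_j\asymp2^j$ and parameters $a_j\to a_0$ with the following properties. Let $f_j$, $G_j$ and $\La_j$ be the objects corresponding to $N=N_j$ and $a=a_j$. Then for large $j$:
\begin{enumerate}
\item $G_j^{n_0+j}(0)$ is defined and corresponds to the point $q_t$;
\item $f_j$ satisfies \emph{(A1)} and \emph{(A2)};
\item for any fixed $C$, on the disk $|\zeta|\le C2^{-j}$ the corresponding iterate of $f_j$ has the form $L(\psi^2)$. Here $L$ is the linearizer at $q_t$, the map $\psi$ is univalent, $\psi(0)=0$, and $\sup|\psi|\to0$.
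\end{enumerate}
\end{lem}

\begin{proof}
We have $\log(\La\phi_t(q_t))=N\log\la_0+O(1)$ modulo $2\pi i$. So we can choose $N_j\asymp2^j$ and a branch $s_j(a)$ of this logarithm such that $2^{-j}s_j(a)\to\omega$, uniformly in $a$.

By induction, $\hat G^{-n}(s_j)$ is defined for $n\le j$ and lies within $1/10$ of $2^{-n}s_j$. The choices of $q$ and $n_0$ keep these points at a definite distance from the boundaries of the strips. Let $\sigma_j(a)=\hat G^{-j}(s_j(a))$. Then
\[
2^{-j}s_j=\sigma_j+\sum_{n<j}2^{-n-1}\gamma\big(G^n(e^{\sigma_j})\big).
\]
For fixed $n$, the summand is asymptotic to the corresponding summand of $\beta_a(\sigma_j)$. The tails are uniformly small. Hence $\sigma_j(a)\to\beta_a^{-1}(\omega)$ uniformly, and therefore
\begin{equation}\label{hurwitz}
G^{n_0}(0)-e^{\sigma_j(a)}\ \longrightarrow\ g_a^{n_0}(0)-\exp\beta_a^{-1}(\omega).
\end{equation}
The limit vanishes at $a_0$. It is not identically zero, because the escape rate of the critical orbit is not locally constant on $\C\sm\mathcal M$. By Hurwitz's Theorem, the left side has isolated zeros $a_j\to a_0$. This gives (1).

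The points $G_j^n(0)$, $1\le n<n_0+j$, are different from $0$. So $0$ is a simple critical point of $G_j^{n_0+j}$, and the $f_j$-orbit of $c_1$ meets no critical point on its way to $q_t$. The orbits of $c_2,\dots,c_k$ keep their relations and stay close to the unperturbed ones. This gives (A1). Near $a_j$, the new relation for $c_1$ is equivalent to the vanishing of the left side of (\ref{hurwitz}). The zero $a_j$ is isolated, and the other $k-1$ relations cut out our branch of the curve. This gives (A2).

On the disk $|\zeta|\le C2^{-j}$, the function $G_j^{n_0}(\zeta)-G_j^{n_0}(0)$ is the square of a univalent map, and it has size $O(4^{-j})$. Since $|\hat G'|\le3$, the map $\hat G^j$ is univalent on a disk of radius $O(4^{-j})$ about $\sigma_j$. The image has diameter $O((3/4)^j)$. A univalent function of $y^2$ that vanishes at $0$ is the square of a univalent function of $y$. This gives (3).
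\end{proof}

Note that $\log|\La_j|\asymp2^j$. From now on, $\DD$ and $\AAA$ refer to the map $G_j$.

\subsection{Mass of the renormalization domain}

Choose $r>0$ so small that the following holds. On a neighborhood of $\overline\D_r$, the map $g^{n_0}$ is two-to-one with $0$ as its only critical point, and it takes values in $\{|\zeta|>2R\}$. Moreover, the forward images of $\overline\D_r$ stay away from $0$. Let
\[
X=\{r\le|\zeta|\le R\}.
\]
A $g$-orbit that stays in $X$ for $n$ steps is close to $J(g)$ for all but the last $O(1)$ of them. So (F3) and Lemma \ref{stability} give
\begin{equation}\label{little}
S_n(G_j,X,\cdot)\le C\theta^n,\qquad\theta<1,
\end{equation}
for all large $j$. All the preimages of $0$ under positive iterates of $G_j$ lie in $X$.

Let $Z_j$ consist of the marked critical points of $f_j$, together with the points of $\DD$ whose $G_j$-orbit either hits $0$ or never leaves $\DD$.

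\begin{lem}\label{small}
For every $\eps>0$ there is $\rho\in(0,\rho_0]$ such that for all large $j$ and all subconformal measures $\nu$ of $f_j$,
\[
\nu(W_\rho\sm Z_j)\le\eps|\nu|.
\]
\end{lem}

\begin{proof}
We split $W_\rho\sm Z_j$ into several regions. The terms $o(1)$ refer to $j\to\infty$ and are uniform in $\nu$.

\smallskip\noindent{\it Outside $\DD$.}
For $l\ge2$, the point $c_l$ lands on $p_l$. So Lemma \ref{annuli} applies near $c_l$ with $x=0$. Near $c_1$ we apply it to (\ref{fold}). Outside $\DD$ we have $|\phi_t|^2>\eta^2/|\La_j|\ge\theta|x(t)|$, with $\theta>0$ independent of $j$. Altogether, $W_\rho\sm(\DD\cup Z_j)$ has mass at most $C\rho^\de|\nu|$ for small $\rho$ and large $j$, with $C$ independent of $\rho$ and $j$.

\smallskip\noindent{\it The annulus $\AAA$.}
By (\ref{square}), each point of $\AAA$ leaves $\DD$ after $n\le j+O(1)$ iterates of $G_j$. The last point of its orbit in $\DD$ has modulus $\gtrsim|\La_j|^{1/4}$. Since $|G_j'(\zeta)|\ge|\zeta|\ge1$ on $\AAA$, we get $|DG_j^n|\gtrsim|\La_j|^{1/4}$. The map $G_j^n$ is at most $2^n$-to-one. Summing (\ref{crude}) over $n$, we obtain
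\begin{equation}\label{massA}
\nu(\AAA)\lesssim2^j|\La_j|^{-\de/4}|\nu|.
\end{equation}

\smallskip\noindent{\it The region $0<|\zeta|<r$.}
The map $G_j^{n_0}$ sends $\{2^{-j}\le|\zeta|<r\}$ into $\AAA$. It is at most two-to-one there, with derivative $\gtrsim2^{-j}$. By (\ref{crude}) and (\ref{massA}), this set has mass
\[
\lesssim2^{j(1+\de)}|\La_j|^{-\de/4}|\nu|=o(1)|\nu|,
\]
because $\log|\La_j|\asymp2^j$. The set $\{0<|\zeta|<2^{-j}\}$ also has mass $o(1)|\nu|$, by Lemma \ref{landing}(3) and Lemma \ref{annuli} with $x=0$.

\smallskip\noindent{\it The annulus $X$.}
Every point of $X\sm Z_j$ eventually leaves $X$. At that moment it lands in $\AAA\cup\{0<|\zeta|<r\}$. By (\ref{pull}) and (\ref{little}),
\[
\nu(X\sm Z_j)\lesssim\nu\big(\AAA\cup\{0<|\zeta|<r\}\big)=o(1)|\nu|.
\]

\smallskip
Thus $\nu(W_\rho\sm Z_j)\le(C\rho^\de+o(1))|\nu|$.
\end{proof}

\section{The Recursive Estimate}\label{recursive}

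We can now show that the perturbation raises the dimension without disturbing the measures.

\begin{prop}\label{step}
The maps $f_j\to f$ are admissible for large $j$, and they have the following properties.
\begin{enumerate}
\item $\limsup_j\Xi(f_j,z)\le\Xi(f,z)$ for $z=z_0$ and for $z=c_l$, $l\ge2$. (On the left, $c_l$ is the critical point of $f_j$.)
\item $\mu_l(f_j)\to\mu_l(f)$ weakly, for all $l=1,\dots,k$.
\item $\liminf_j\HD_\hyp(J(f_j))\ge\HD(J(g))$.
\item The largest atom of $\mu_1(f_j)$ has mass at most $Kw(g)/\Xi(g,0)+o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\eps<1/K$, and let $\rho$ be given by Lemma \ref{small}.

We first note a property of $Z_j$. Its points do not escape under $f_j$. Furthermore, $0$ is the only critical point of $G_j$ in $\DD$, and it is simple. Together with (A1), this shows that the $f_j$-orbit of a point of $Z_j$ does not meet $c_l$, $l\ge2$, unless this point is $c_l$ itself. Hence
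\begin{equation}\label{null}
\nu_z(Z_j\sm\{z\})=0\qquad\text{for }z=z_0,c_2,\dots,c_k.
\end{equation}

\smallskip\noindent(1)
Let $z$ be one of these points. Consider the truncated measure $\nu=\nu_z^{[m]}$ of $f_j$, and let $M=|\nu|$. This number is finite, whether or not the whole series converges.

Let $y$ be a preimage of $z$ of order $n\le m$. If none of the points $y,\dots,f_j^{n-1}y$ lies in $W_\rho$, then $y$ contributes to $\Xi^\rho(f_j,z)$. Otherwise, let $x\ne z$ be the first of them that does. Then the mass of $y$ is the mass of $x$ times a term of $\Xi^\rho(f_j,x)$. Therefore
\[
M\le\Xi^\rho(f_j,z)+\int_{W_\rho\sm\{z\}}\Xi^\rho(f_j,x)\,d\nu(x).
\]
For large $j$, the integrand is at most $K$ by Lemma \ref{restricted}(3). By (\ref{null}) and Lemma \ref{small}, the domain of integration has mass at most $\eps M$. We arrive at
\begin{equation}\label{rec}
M\le\Xi^\rho(f_j,z)+K\eps M,
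\end{equation}
for all $j$ beyond a threshold that does not depend on $m$. Letting $m\to\infty$, we get
\[
\Xi(f_j,z)\le\frac{\Xi^\rho(f_j,z)}{1-K\eps}.
\]
Now apply Lemma \ref{restricted}(2) and let $\eps\to0$. This proves (1).

In particular, $f_j$ satisfies (A3). By Lemma \ref{landing} it is admissible, so all the measures $\mu_l(f_j)$ are defined.

\smallskip\noindent(2)
Let $\mu$ be a weak limit point of $\mu_l(f_j)$. By (F2) and (F4), it is a $\de$-conformal probability measure on $J(f)$. Let $l'\ne l$. The measure $\mu_l(f_j)$ gives no mass to $Z_j\cap\D_\rho(c_{l'})$. For $l\ge2$ this is (\ref{null}). For $l=1$ this set is a single critical point, which is not a preimage of $c_1$.

By Lemma \ref{small}, the open disk $\D_\rho(c_{l'})$ has $\mu$-mass at most $\eps$. As $\eps$ is arbitrary, $\mu(\{c_{l'}\})=0$. Lemma \ref{simplex} now gives $\mu=\mu_l(f)$.

\smallskip\noindent(3)
The hyperbolic set $J(g)$ continues to a hyperbolic set of $G_j$, whose dimension tends to $\HD(J(g))$. The union of its images under the iterates of $f_j$ is a hyperbolic set of $f_j$.

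\smallskip\noindent(4)
Consider the terms of $\Xi(f_j,c_1)$ that come from the $G_j$-preimages of $0$. These preimages lie in $X\cup\{0\}$, where the distortion of the coordinate $\zeta$ tends to $1$. The terms of any fixed order converge to those of $\Xi(g,0)$. The terms of high order are uniformly small, by (\ref{little}). Thus the largest of these terms is at most $w(g)+o(1)$, and
\[
\liminf_j\Xi(f_j,c_1)\ge\Xi(g,0).
\]
So the atoms of $\mu_1(f_j)$ in $Z_j$ have mass at most $w(g)/\Xi(g,0)+o(1)$. By Lemma \ref{small}, the other atoms in $W_\rho$ have mass at most $\eps$.

Every remaining atom $y$ has a first iterate $x\in W_\rho$. By Lemma \ref{restricted}(3), the mass of $y$ is at most $K$ times the mass of $x$. Since $\eps$ is arbitrary, (4) follows.
\end{proof}

\section{Passing to the limit}\label{limit}

\begin{thm}\label{main}
Let $f_0$ be an admissible map in a marked family, and let $0\le k_0<k$. Arbitrarily close to $f_0$, the family contains a map $f$ with the following properties.
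\begin{enumerate}
\item The marked critical points do not escape, and $K(f)=J(f)$ has zero area.
\item $\Xi(f,z_0)<\infty$.
\item The hyperbolic, Hausdorff and Minkowski dimensions of $J(f)$ are equal to $\de$. Its $\de$-dimensional Hausdorff and packing measures vanish.
\item The $\de$-conformal probability measures on $J(f)$ are the convex combinations of $k$ measures $\mu_1,\dots,\mu_k$. These give full mass to pairwise disjoint sets of Hausdorff dimension zero.
\item The measure $\mu_l$ is purely atomic for $l\le k_0$, and non-atomic for $l>k_0$.
\end{enumerate}
\end{thm}

\subsection{The induction}

Fix a metric for the weak topology on the compact space of probability measures on $\bD$. Choose a sequence $l_n\in\{k_0+1,\dots,k\}$ that takes every value infinitely often. Let $B_0\subset\TT$ be a small closed ball about the parameter of $f_0$. Let each $\NN_0^l$ be the whole space of probability measures. Finally, take $C_0$ larger than $\Xi(f_0,z_0)$ and than all the $\Xi(f_0,c_l)$.

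We construct admissible maps $f_n$, closed balls $B_n\subset B_{n-1}$ centered at their parameters, and closed balls $\NN_n^l\subset\NN_{n-1}^l$ centered at the measures $\mu_l(f_n)$. All radii will be at most $1/n$, and the following conditions will hold for $n\ge1$.

\begin{itemize}
\item[(a)] $\Xi(f_n,z_0)<C_0$, and $\Xi(f_n,c_l)<C_0$ for $l\le k_0$.
\item[(b)] For $\tau\in B_n$ we have $\area K(f_\tau)<1/n$ and $\HD_\hyp(J(f_\tau))>\de-1/n$.
\item[(c)] For $\tau\in B_n$, every $\de$-conformal probability measure on $J(f_\tau)$ lies within $1/n$ of the convex hull of $\mu_1(f_n),\dots,\mu_k(f_n)$.
\item[(d)] All atoms of all measures in $\NN_n^{l_n}$ have mass less than $1/n$.
\item[(e)] There are pairwise disjoint open sets $O_n^1,\dots,O_n^k$ such that $\mu(O_n^l)>1-2^{-n}$ for all $\mu\in\NN_n^l$. Each $O_n^l$ is a finite union of disks $D$ with $\sum(\diam D)^{1/n}<2^{-n}$.
\end{itemize}

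Suppose that $f_{n-1}$ has been constructed, and let $K$ be its constant from \S\ref{admissible}. By Lemma \ref{choice}, there is $g$ with
\[
\de-1/n<\HD(J(g))<\de,\qquad Kw(g)/\Xi(g,0)<1/n.
\]
Apply Proposition \ref{step} to $f_{n-1}$ and $g$, with $c_{l_n}$ in the role of $c_1$. Let $f_n$ be a far enough term of the resulting sequence. Then its parameter lies in the interior of $B_{n-1}$, the measures $\mu_l(f_n)$ lie in the interiors of the $\NN_{n-1}^l$, and (a) holds. Moreover, $\HD_\hyp(J(f_n))>\de-1/n$, and all atoms of $\mu_{l_n}(f_n)$ have mass less than $1/n$.

Take $B_n$ small enough. Then (b) holds by (F1) and (F4), and (c) holds by (F2) and Lemma \ref{simplex}.

The measures $\mu_l(f_n)$ are purely atomic, with pairwise disjoint sets of atoms. For each $l$, take finitely many atoms of total mass greater than $1-2^{-n}$. Let $O_n^l$ be a union of tiny disks about them. The mass of an open set is lower semicontinuous in the measure, and the mass of the largest atom is upper semicontinuous. So (d) and (e) hold when the balls $\NN_n^l$ are small enough. This completes the induction.

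Let $f=\lim f_n$ and $\mu_l=\lim\mu_l(f_n)$. The parameter of $f$ lies in every $B_n$, and $\mu_l$ lies in every $\NN_n^l$.

\subsection{Dimension}

The marked critical points do not escape under any $f_n$, so they do not escape under $f$. By (b), $K(f)$ has zero area, and so it coincides with $J=J(f)$. By (a) and Fatou's Lemma, $\Xi(f,z_0)\le C_0$. This proves assertions (1) and (2) of Theorem \ref{main}.

By (b), we have $\HD_\hyp(J)\ge\de$. For the opposite bound we follow \cite{B}. The compact set $Y=\bD\sm f^{-1}(\Delta)$ is disjoint from $J$ and from the forward images of the critical points. Cover it by finitely many disks centered on $Y$ whose doubles are also disjoint from these sets. Let $\mathcal H$ be the family of all iterated pullbacks of these disks. It covers $\Delta\sm J$.

The set $\bD\sm J$ is connected. So by the Koebe Theorem, assertion (2) implies
\[
\sum_{H\in\mathcal H}(\diam H)^\de<\infty.
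\]
The Koebe Theorem also shows that $\diam H\lesssim\operatorname{dist}(H,J)$. Let $V_n$ be the area of the $2^{-n}$-neighborhood of $J$. Since $J$ has zero area, for large $n$ we have
\[
V_n\lesssim\sum_{\diam H\le C2^{-n}}(\diam H)^2.
\]
Using that $\de<2$, we conclude that
\begin{equation}\label{minkowski}
\sum_n2^{n(2-\de)}V_n<\infty.
\end{equation}
So the upper Minkowski dimension of $J$ is at most $\de$, and all three dimensions are equal to $\de$.

Next, consider disjoint disks centered on $J$. At most $C4^nV_n$ of them have radius in $(2^{-n-1},2^{-n}]$. So if all the radii are small, then the sum of their $\de$-th powers is bounded by a constant times a tail of the series (\ref{minkowski}). Hence the packing measure of $J$ is zero, and then so is the Hausdorff measure. This proves (3).

\subsection{Measures}

By (F2), the $\mu_l$ are $\de$-conformal probability measures on $J$. By (c), every other one is a convex combination of them. Let
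\[
E_l=\bigcup_m\bigcap_{n\ge m}O_n^l.
\]
By (e), these sets are pairwise disjoint, have Hausdorff dimension zero, and satisfy $\mu_l(E_l)=1$. This proves (4). It also shows that each $\mu_l$ is an extreme point of the set of $\de$-conformal probability measures.

If $l>k_0$, then (d) applies to $\mu_l$ for infinitely many $n$. So $\mu_l$ has no atoms.

If $l\le k_0$, then by (a) the measure $\mu_l(f_n)$ has an atom of mass at least $1/C_0$ at the critical point $c_l$ of $f_n$. Passing to the limit, we get $\mu_l(\{c_l\})\ge1/C_0$. The grand orbit of $c_l$ is countable and completely invariant. So the restrictions of $\mu_l$ to this set and to its complement are both conformal. Since $\mu_l$ is extreme, the second restriction vanishes. This proves (5), and with it Theorem \ref{main}. \qed

\subsection{Proof of Theorems A--D}

For the map of Theorem \ref{main} we have $\de_*=\HD_\hyp(J)=\HD(J)=\de$. So its $\de$-conformal probability measures are exactly its geometric measures.

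Apply Theorem \ref{main} to the map in Lemma \ref{examples}(ii). This gives Theorems B and C in degree $2k+1$.

Now apply it to the maps in Lemma \ref{examples}(i), after an affine change of coordinate. All their critical points are marked, so the resulting Julia sets are connected. This gives the first part of Theorem D. The second part follows, because Misiurewicz parameters are dense in $\partial\mathcal M$ and their Julia sets have dimension less than two.

The Chebyshev polynomial of degree $k+1$ has Julia set $[-2,2]$. Its critical points are simple, lie in $(-2,2)$, and are mapped to $\pm2$. Hence it satisfies the assumptions of Theorem D for every $\de\in(1,2)$. This gives the connected case of Theorems B and C. Taking $k=2$, with $k_0=1$ and then $k_0=0$, we obtain Theorem A. \qed

\section{Remarks and open problems}\label{remarks}

\subsection{Where the atoms are}

The critical relations of $c_1,\dots,c_{k_0}$ are preserved at every step of the construction. So the atoms in Theorem B sit on the preimages of {\it preperiodic} critical points. In the absence of recurrent critical points this is impossible \cite{U}. Thus a geometric measure can acquire an atom at one critical point solely because of the behavior of another one.

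\subsection{The unicritical case}

For $k=1$ our construction gives quadratic polynomials whose geometric measure is unique and non-atomic, though of dimension zero. It says nothing about the following question.

\begin{problem}
Can a unicritical polynomial with $\HD(J)<2$ have an atomic geometric measure, or more than one geometric measure?
\end{problem}

\subsection{The number of measures}

In the connected examples there is exactly one extreme geometric measure for each finite critical point.

\begin{problem}
Is the number of extreme geometric measures of a rational map always bounded by the number of its critical points?
\end{problem}

All the measures constructed here have Hausdorff dimension zero. This is a consequence of the speed at which the maps $f_n$ converge.

\begin{problem}
Can a Julia set of dimension $\de<2$ carry two distinct extreme geometric measures, both of Hausdorff dimension $\de$?
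\end{problem}

\end{document}
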